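# Rigorous Bounds on the Finite Size Scaling Amplitude at the Integer Quantum Hall Transition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Numerical studies of the integer quantum Hall transition (IQHT) extrapolate the ratio $\Gamma_M=M/\xi_M$ of the circumference of a cylinder to its localization length. The fits presuppose that this ratio stays bounded at criticality. We prove two upper bounds on it for the critical Chalker–Coddington network. The first is $\Gamma_M\le2\mathfrak g(M/2)$, where $\mathfrak g$ is a logarithmic conductivity of wide samples. It contains no unknown constant and no finite size correction, and it extends to the higher Lyapunov exponents. Thus bounded $\mathfrak g$ forces $\xi_M\ge cM$. The second bound, $\Gamma_M\le C\ln M$, gives $\xi_M\ge cM/\ln M$ with no assumption. It follows from a new comparison between static disorder and disorder that is repeatedly resampled.

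---

Much of what is known about the IQHT comes from the Chalker–Coddington (CC) network [1] on long cylinders. Obuse, Gruzberg and Evers [2] fitted the critical data to
$$\Gamma_M=\Gamma_c\,(1+a_1M^{y}+a_2M^{2y}+\dots)\tag{1}$$
and found $\Gamma_c/\pi=0.257\pm0.002$ and $|y|\gtrsim0.4$. Other forms of the corrections had given smaller amplitudes [3,4]. Later work has not settled the matter. Tight-binding data are compatible with Eq. (1) [5]. Zirnbauer's conformal field theory [6] instead implies $\Gamma_c/\pi=1/4$ with logarithmic corrections, and it has numerical support [7,8].

All these analyses assume that $\Gamma_M$ has a finite limit. Data with a slow drift cannot establish this, and little has been proved. Asch, Bourget and Joye [9] showed that $\xi_M$ is finite and computed the mean Lyapunov exponent. For Landau Hamiltonians, a jump of the Hall conductance implies dynamical delocalization [10], but this does not control $\xi_M$. Marston and Tsai [11] argued for criticality by adapting the Lieb–Schultz–Mattis theorem [12] to a supersymmetric spin chain. That chain describes disorder averages, whereas $\xi_M$ describes typical samples. We know of no published proof that the critical $\xi_M$ diverges with $M$.

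Here we bound $\Gamma_M$ analytically. Let $\lambda_1\le\dots\le\lambda_{M/2}$ be the nonnegative Lyapunov exponents at the critical point, so that $\Gamma_M=M\lambda_1$. For a cylinder of length $s$ and circumference $W$, with transmission matrix $t$, define
$$\mathfrak g(s)=\liminf_{W\to\infty}\frac sW\,\big\langle-\ln\det(1-t^\dagger t)\big\rangle .\tag{2}$$
This is the Landauer conductivity with each transmission eigenvalue $T$ replaced by $-\ln(1-T)$. The determinant is the probability that no electron is transmitted in one attempt [13].

**Theorem 1.** *If $M=2ks$ with $s$ even and $k\ge1$, then*
$$M(\lambda_1+\dots+\lambda_k)\le2k^2\,\mathfrak g(s).$$
*In particular $\Gamma_M\le2\mathfrak g(M/2)$ whenever $4$ divides $M$.*

**Theorem 2.** *There is an absolute constant $C$ such that $\Gamma_M\le C\ln M$ for all even $M$.*

We label the links of the network by sites $(i,j)\in\mathbb Z^2$, with $j$ taken modulo $M$. From $(i,j)$ the wave steps to $(i+(-1)^j,j)$ or to $(i,j+(-1)^i)$. The nodes are the unit squares whose lower left corner has $i+j$ even. The network equation is $\psi=ZS\psi$. Here $Z$ is the diagonal matrix of independent uniform phases $z_e$, and $S$ is the direct sum of the unitary $2\times2$ node matrices.

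At criticality all entries of the node matrices have modulus $2^{-1/2}$. Two such matrices differ by diagonal phases, which can be absorbed in $Z$. Hence every isometry preserving the arrows preserves the distribution of the model, up to a gauge transformation. These isometries include:

- the translations by $2\mathbb Z^2$;
- the quarter turn $(i,j)\mapsto(2-j,i-1)$;
- the reflection $(i,j)\mapsto(j,i)$;
- the glides $(i,j)\mapsto(i+1,-j)$ and $(i,j)\mapsto(-i,j+1)$.

The transfer matrix $\mathbb T_L$ across $L$ layers of nodes has singular values $e^{\pm\kappa_n}$, with $\kappa_n/L\to\lambda_n$ almost surely and in mean. The transmission eigenvalues are $\cosh^{-2}\kappa_n$.

We use Jensen's formula in three forms:

- **(J1)** If $f$ is analytic on the closed unit polydisc in some of the phases, the average of $\ln|f|$ over them is at least $\ln|f(0)|$.
- **(J2)** $\langle\ln|\alpha+\beta z|\rangle=\ln\max(|\alpha|,|\beta|)$.
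- **(J3)** $\langle\ln|\det(1-zA)|\rangle=0$ if $\|A\|\le1$.

By (J3) and the series rule $t_{12}=t_2(1-r_1'r_2)^{-1}t_1$, the quantity $\langle\ln|\det t|\rangle$ is additive over layers. This gives the sum rule of Ref. [9],
$$\lambda_1+\dots+\lambda_{M/2}=\tfrac M4\ln2 .\tag{3}$$

***Method I (the strip decomposition method).*** We prove Theorem 1 by estimating one determinant from above and from below. Twisted determinants of this kind are familiar for transfer matrices [14] and dimer models [15].

Close the cylinder into a torus of even length $W$. Multiply every step to the right by $e^{\theta}$ and every step to the left by $e^{-\theta}$, where $\operatorname{Re}\theta=h\ge0$. Call the result $S_\theta$ and put $D(\theta)=\det(1-ZS_\theta)$.

*Step 1: upper bound.* Solve the two equations of each node for the two amplitudes on its right. The matrix that is inverted has determinant of modulus $e^{-h}/\sqrt2$, and the resulting transfer matrix is $e^\theta$ times the untwisted one. Therefore
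$$|D(\theta)|=(e^{-h}/\sqrt2)^{WM/2}\,\big|\det(1-e^{W\theta}\mathbb T_W)\big|.$$
The last factor is at most $\prod_{n,\pm}(1+e^{hW\pm\kappa_n})$. With Eq. (3) we get, uniformly in $\operatorname{Im}\theta$,
$$\langle\ln|D(\theta)|\rangle\le W\sum_n\max(h-\lambda_n,0)+o(W).\tag{4}$$

*Step 2: decomposition.* Call the rows $j=0,2s,4s,\dots$ *empty* and the rows $j=s,3s,\dots$ *full*. They cut the torus into $2k$ strips.

The determinant is affine in each phase. Set $z_e=0$ on the empty rows, and keep only the coefficient of $z_e$ on the full rows. By (J2), this can only decrease $\langle\ln|D|\rangle$.

The first operation deletes the empty links. The second removes the diagonal entry $1$ of each full link. Every remaining entry is then either a diagonal entry inside one strip or belongs to a node of one strip. So the determinant factorizes, and each strip contributes
$$F(\theta)=\pm\det(1-A_\theta)\,\det r_\theta .$$
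Here $A_\theta$ is $ZS_\theta$ restricted to the interior links of the strip, and $r_\theta$ is the reflection matrix on its full side. Thus
$$\langle\ln|D(\theta)|\rangle\ge\sum_{\rm strips}\langle\ln|F(\theta)|\rangle.\tag{5}$$
After a quarter turn, a strip is the cylinder of Eq. (2). By (J3),
$$\langle\ln|F(0)|\rangle=-\tfrac12E_W,\qquad E_W=\langle-\ln\det(1-t^\dagger t)\rangle .$$

*Step 3: half-integer flux.* Each term of $F$ consists of disjoint cycles and paths. The paths join the incoming links of the full row to its outgoing links, and these two kinds alternate along the row. Hence the net number of rightward steps between neighboring columns alternates between two consecutive integers. It follows that
$$F(\theta)=\sum_mF_m\,e^{mW\theta},\qquad m\in\mathbb Z+\tfrac12,\quad|m|\le s .$$

We claim that $|F_m|$ and $|F_{-m}|$ have the same distribution. For imaginary $\theta$, let $\mathcal U$ be the unitary matrix formed by all nodes of the strip, including the interior phases. Pair incoming with outgoing links on each side, so that $\mathcal U$ is indexed by the interior $I$, the top $T$ and the bottom $B$. If the top row is full,
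$$F^{\rm top}=\pm\sum_{Y\subset I}(-1)^{|Y|}\det\mathcal U[Y\cup T],$$
a sum of principal minors. The same formula with $B$ gives $F^{\rm bot}$. Jacobi's identity for a unitary matrix reads
$$\det\mathcal U[Y\cup T]=\det\mathcal U\;\overline{\det\mathcal U[(I\setminus Y)\cup B]} .$$
The determinant of each node is independent of $\theta$. So $F^{\rm top}(\theta)$ is a constant phase times $\overline{F^{\rm bot}(\theta)}$, which gives $|F^{\rm top}_m|=|F^{\rm bot}_{-m}|$.

Since $s$ is even, the glide $(i,j)\mapsto(i+1,s-j)$ is a symmetry of the strip. It exchanges top and bottom and preserves horizontal steps. So $|F_m^{\rm top}|$ and $|F_m^{\rm bot}|$ have the same distribution, and the claim follows.

*Step 4: lower bound.* Each nonzero $F_m$ is affine in each of at most $sW$ phases, and the variance of $\ln|\alpha+\beta z|$ is at most $\pi^2/12$. The Efron–Stein inequality [16] bounds a variance by the sum of the mean single-variable variances. It gives $\operatorname{Var}\ln|F_m|\le sW$.

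Since $|F(0)|\le2s\max_m|F_m|$, some deterministic $m$ therefore satisfies
$$\langle\ln|F_m|\rangle\ge-\tfrac12E_W-o(W).$$
By Step 3 we may take $m\ge\frac12$.

For a polynomial of degree $d$, the mean of $\ln|p|$ on the unit circle is at least $\ln|p_n|-d\ln2$, for every coefficient $p_n$ [17]. So the average of $\langle\ln|F(\theta)|\rangle$ over $\operatorname{Im}\theta$ is at least $\frac12hW-\frac12E_W-o(W)$.

Insert this in Eq. (5), compare with Eq. (4), and let $W\to\infty$ along a sequence realizing Eq. (2). We obtain
$$\sum_n\max(h-\lambda_n,0)\ge kh-k\,\mathfrak g(s)/s .$$
The choice $h=\lambda_k$ proves Theorem 1. ∎

***Method II (the resampling method).*** For Theorem 2 we may assume that $M$ is large, because Eq. (3) covers bounded $M$. Put
$$L=M^2,\qquad N=M^{25},\qquad\zeta=1-1/N,\qquad A=\zeta ZS .$$
The weak absorption $\zeta$ is removed at the end. For a finite set $\Lambda$ of links, let $G_\Lambda=(1-P_\Lambda AP_\Lambda)^{-1}$, where $P_\Lambda$ projects on $\Lambda$. For every configuration $\omega$ of phases, $\|G_\Lambda\|\le N$ and $\operatorname{Re}G_\Lambda(e,e)\ge\frac12$.

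Let $\Omega$ consist of the columns $-M\le i\le L+M$. Write $G=G_\Omega$ and $V=|\Omega|\le2M^3$. Take the column $\Sigma=\{i=-1\}$ as a source, and define
$$\Psi(f)=\max_{a\in\Sigma}|G(f,a)|,\qquad K(\delta)=\{f\in\Omega:\Psi(f)>\delta\}.$$

From now on a *path* is a nearest-neighbor path, regardless of the arrows, and distances are in the maximum norm. For $K\subset\Omega$, let $\mathcal C_\omega(K)$ be the set of links joined to some $e\in K$ by a path along which $|G(\cdot,e)|>N^{-13}$. This set contains $K$, increases with $K$, and is connected if $K$ is.

The key fact is that lowering the level $\delta$ by a fixed power of $N$ is as good as applying $\mathcal C$ with fresh disorder.

**Lemma 1.** *Let $\Phi$ be an increasing function from subsets of $\Omega$ to $[0,1]$. Let $\omega'$ be an independent copy of the phases, and let $0<\delta\le\frac14$. Then*
$$\big\langle\Phi\big(K(\delta N^{-21})\big)\big\rangle\ge\big\langle\Phi\big(\mathcal C_{\omega'}(K(\delta))\big)\big\rangle-M^{-10}.$$

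With fresh disorder the set advances a macroscopic distance. Let $X(K)$ be the rightmost column of $K$, and let $\ell_0=\lfloor M/1000\rfloor$.

**Lemma 2.** *There is an absolute constant $p>0$ with the following property. If $K\supset\Sigma$ is connected and $X(K)\le L$, then for independent $\omega_1,\omega_2$,*
$$\mathbb P\big[X(\mathcal C_{\omega_2}\mathcal C_{\omega_1}K)\ge X(K)+\ell_0\big]\ge p .$$

Finally, let $H$ consist of the columns $0,\dots,L$. Let $\tau_L$ be the largest $|G_H(f,e)|$ with $e$ in column $0$ and $f$ in column $L$, both in even rows.

**Lemma 3.** *Always $\tau_L\ge e^{-CL}$. Moreover,*
$$\lambda_1\le\frac{-\langle\ln\tau_L\rangle+(M+2)\ln2}{L+4}.$$

The lemmas are proved in the Supplemental Material.

*Proof of Theorem 2.* Let $\Phi(K)$ be the indicator of $X(K)>L$. The map $\Phi\mapsto\langle\Phi(\mathcal C_\omega(\cdot))\rangle$ preserves increasing functions, so Lemma 1 can be iterated. Since $K(\frac14)\supset\Sigma$,
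$$\mathbb P\big[X(K(\tfrac14N^{-21n}))>L\big]\ge\mathbb P\big[X(\mathcal C_{\omega_n}\cdots\mathcal C_{\omega_1}\Sigma)>L\big]-nM^{-10},$$
with independent $\omega_1,\dots,\omega_n$. Take $n=C_1M$ with $C_1$ a large even integer. By Lemma 2 and Hoeffding's inequality, the right side exceeds $1-1/M$.

Let $P_-$ and $P_+$ project on the parts of $\Omega$ to the left and right of $H$. Let $G'$ be the Green function with the right part removed. Two resolvent identities give
$$P_+GP_-=P_+GP_+\,A\,G_H\,A\,P_-G'P_- .$$
Hence $\Psi(f)\le N^2M\tau_L$ for every $f$ to the right of $H$.

So $-\ln\tau_L\le CM\ln M$ with probability at least $1-1/M$. On the remaining event, $-\ln\tau_L\le CM^2$. Therefore $-\langle\ln\tau_L\rangle\le CM\ln M$, and Lemma 3 gives $\lambda_1\le C\ln M/M$. ∎

The theorems have the following consequences.

(i) The drift of $\Gamma_M$ cannot turn into growth faster than $\ln M$ at any scale. This excludes $\xi_M\sim M^z$ with $z<1$.

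(ii) If $\mathfrak g$ is bounded, then so is $\Gamma_M$ along multiples of $4$, and $\limsup\Gamma_M\le2\limsup\mathfrak g$ along them. This holds whether the corrections to scaling are powers or logarithms.

(iii) Theorem 1 is exact at finite size and applies to every circumference used in Ref. [2]. As an illustration only, the bimodal distribution of transmission eigenvalues [18] would give $\mathfrak g=\pi^2\sigma_{xx}/4$, and hence $\Gamma_c\le\pi^2\sigma_{xx}/2$.

***Conclusions.*** The linear growth of $\xi_M$ assumed in finite size scaling holds as a lower bound up to one logarithm. It holds without the logarithm if the conductivity (2) is bounded. We have not proved that $\mathfrak g$ is bounded, and we give no matching upper bound on $\xi_M$. The values of $\Gamma_c$, $y$ and $\nu$ remain undetermined.

---

# Supplemental Material

*We prove Lemmas 1–3 and compare the theorems with earlier results. The letters $c$ and $C$ denote positive absolute constants.*

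## I. Green function analysis

### A. Three elementary estimates

**(E1)** *Let $\eta<\frac12$, $|\Lambda|\le V$ and $|G_\Lambda(f,e)|\ge N^2\eta$. Then $\Lambda$ contains a path from $e$ to $f$ along which $|G_\Lambda(\cdot,e)|>\eta$. It also contains one along which $|G_\Lambda(f,\cdot)|>\eta$.*

Put $\psi=G_\Lambda(\cdot,e)$. Let $\Lambda_0$ be the component of $e$ in $\{|\psi|>\eta\}$, and let $\partial$ be the set of its other neighbors in $\Lambda$. Then $|\psi|\le\eta$ on $\partial$. On the remainder $\Lambda_1$ we have $\psi=G_{\Lambda_1}P_{\Lambda_1}AP_\partial\psi$, so $|\psi|\le N\sqrt V\eta<N^2\eta$. Hence $f\in\Lambda_0$. Transposition gives the second path.

**(E2)** *For fixed $a,e,f\in\Omega$, with probability at least $1-1/N$,*
$$|G(f,a)|\ge N^{-3}\,|G(f,e)\,G(e,a)|.\tag{S1}$$

This is a rank-one argument of the type used in Ref. [19]. It is trivial if $e\in\{a,f\}$. Otherwise let $G^0$ be $G$ at $z_e=0$, and put
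$$w=\zeta z_e,\quad\alpha=G^0(f,a),\quad u=G^0(f,e),\quad v=(SG^0)(e,a),\quad\kappa=(SG^0)(e,e).$$
Then
$$G(e,e)=\frac1{1-w\kappa},\quad G(f,e)=\frac u{1-w\kappa},\quad G(e,a)=\frac{wv}{1-w\kappa},\quad G(f,a)=\frac{\alpha+w\beta}{1-w\kappa},$$
where $\beta=uv-\alpha\kappa$. Since $G$ exists for all $|w|\le\zeta$, we have $\zeta|\kappa|<1$. Hence $\max(|\alpha|,\zeta|\beta|)\ge\zeta|uv|/2$.

For $0\le\rho\le1$, the quantity $|1+\rho e^{i\phi}|$ is at least $|\sin\phi|$, and it is at least $1$ if $\cos\phi\ge0$. So $|\alpha+w\beta|\ge\zeta|uv|/(2N)$, except with probability at most $1/N$. Together with $|G(e,e)|\le N$, this gives Eq. (S1).

**(E3)** *Fix the phases in $Q\subset\Omega$, and suppose $|G_Q(f,e)|\ge N^{-5}$. Then $f\in\mathcal C_\omega(\{e\})$ with conditional probability at least $\frac12$.*

By (J1), the nonnegative variable $\ln(N/|G(f,e)|)$ has conditional mean at most $6\ln N$. Markov's inequality gives $|G(f,e)|\ge N^{-11}$ with probability at least $\frac12$. Now apply (E1).

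### B. Proof of Lemma 1

We use the van den Berg–Kesten–Reimer inequality for continuous variables [20]. Let $\mathcal A,\mathcal B$ be Borel events depending on finitely many independent uniform variables. Say that $\omega\in\mathcal A\,\square\,\mathcal B$ if there is a set $\Lambda$ of coordinates such that:

- every configuration equal to $\omega$ on $\Lambda$ lies in $\mathcal A$;
- every configuration equal to $\omega$ off $\Lambda$ lies in $\mathcal B$.

Then $\mathbb P[\mathcal A\,\square\,\mathcal B]\le\mathbb P[\mathcal A]\,\mathbb P[\mathcal B]$.

By averaging over $\delta_1\in[\delta/2,\delta]$, we can fix $\delta_1$ so that
$$|\Psi(f)-\delta_1|>\delta/N\quad\text{for all }f\tag{S2}$$
fails with probability at most $4V/N$. Call $\omega$ *good* if Eq. (S2) holds and Eq. (S1) holds for all triples. The probability of not being good is at most $(V^3+4V)/N\le M^{-10}$.

Fix a good $\omega$. Put $\Lambda=K(\delta N^{-3})$ and $\delta'=\delta N^{-21}$, both level sets below being those of $\omega$ unless stated otherwise. Note that $\Sigma\subset\Lambda$. Tildes refer to a second configuration $\tilde\omega$.

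*Changing the phases outside $\Lambda$.* We have
$$\tilde G-G=\tilde G(\tilde A-A)G=\tilde G\,(\tilde ZZ^{-1}-1)(G-1).$$
The middle factor vanishes on $\Lambda$. Applying the identity to a source $a\in\Sigma$ gives
$$|\tilde\Psi-\Psi|\le2N\sqrt V\,\delta N^{-3}\le\delta/N.$$
By Eq. (S2), $\tilde\omega$ has exactly the same set $K(\delta_1)$ as $\omega$.

*Changing the phases inside $\Lambda$.* Let $e\in\Lambda$ and $f\notin K(\delta')$. Equation (S1), with the source attaining $\Psi(e)$, gives
$$|G(f,e)|\le N^3\,\Psi(f)/\Psi(e)\le N^{-15}.$$
In $\tilde G=G+G(\tilde A-A)\tilde G$, the rows of $\tilde A-A$ vanish outside $\Lambda$. Therefore
$$|\tilde G(f,e)|\le(1+2N\sqrt V)N^{-15}\le N^{-13}.$$
Since $K(\delta_1)\subset\Lambda$, it follows that $\mathcal C_{\tilde\omega}(K(\delta_1))\subset K(\delta')$.

For a fixed set $K$ and $u\in[0,1]$, define
$$\mathcal A_K=\{K(\delta_1)=K\},\qquad\mathcal B_{K,u}=\{\Phi(\mathcal C_\omega(K))\le u\}.$$
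We have shown that a good $\omega$ with $\Phi(K(\delta'))\le u$ lies in $\mathcal A_K\,\square\,\mathcal B_{K,u}$ for $K=K(\delta_1)$. Hence
$$\mathbb P[\Phi(K(\delta'))\le u]\le M^{-10}+\sum_K\mathbb P[\mathcal A_K]\,\mathbb P[\mathcal B_{K,u}].$$
The sum equals $\mathbb P[\Phi(\mathcal C_{\omega'}(K(\delta_1)))\le u]$. Integrate over $u$ and use $K(\delta_1)\supset K(\delta)$. ∎

### C. Long connections at criticality

**Lemma 4.** *Let $\ell\le M$ be even and large. The planar network contains a rectangle $Q$ of diameter at most $2\ell$ with the following property. With probability at least $\frac17$, there are $a,b\in Q$ with $\|a-b\|\ge\ell/10$ and $|G_Q(b,a)|\ge1/N$.*

*Proof.* We adapt Kitaev's flow index of a unitary matrix [21]. Consider the interiors $Q_1,Q_2,Q_3$ of
$$[0,\ell]^2,\qquad[\ell,2\ell]\times[0,\ell],\qquad[0,2\ell]\times[0,\ell].$$
Let $G^1_Q$ be $G_Q$ at $\zeta=1$, which exists almost surely. Put $\epsilon=\ell^{-3}$. Call $Q$ *short-ranged* if $|G_Q^1(b,a)|\le\epsilon$ whenever $\|a-b\|\ge\ell/10$.

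The boundary sites of each rectangle, apart from two unused corners, are leads. Incoming and outgoing leads alternate around the boundary ring. The scattering matrix is unitary and equals
$$\mathcal S(f,e)=S(f,e)+\sum_{a,b\in Q}S(f,b)\,G^1_Q(b,a)\,z_a\,S(a,e).$$
If $Q$ is short-ranged, then $|\mathcal S(f,e)|\le2\epsilon$ at ring distance greater than $\rho=\lceil\ell/5\rceil+4$.

For a gap $q$ between consecutive leads, let $J(q)$ be the sum of $\pm|\mathcal S(f,e)|^2$ over pairs that straddle $q$ and are within ring distance $\rho$. The sign is positive when $f$ lies counterclockwise of $e$. For short-ranged rectangles, $J$ has three properties.

(a) *It alternates.* By unitarity, $J$ changes by $1+O(\ell\epsilon^2)$ across an incoming lead and by $-1+O(\ell\epsilon^2)$ across an outgoing lead.

(b) *It is within $o(1)$ of an integer.* Let $\alpha$ be the outgoing leads in the arc $(q,q+4\rho)$. Let $\beta$ be the incoming leads in $(q-2\rho,q+2\rho)$. Put $R=\mathcal S^\dagger P_\alpha\mathcal S$, which is a projection, and $\Pi=P_\beta RP_\beta$. By unitarity, $\operatorname{tr}\Pi$ equals $J(q)$ plus the number of incoming leads in $(q,q+2\rho)$, up to $o(1)$. Also
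$$\operatorname{tr}(\Pi-\Pi^2)=\sum_{e\in\beta,\ e'\notin\beta}|R(e,e')|^2 .$$
No endpoint of $\alpha$ is within $\rho$ of both $e$ and $e'$. So the outgoing leads within $\rho$ of both lie entirely inside $\alpha$ or entirely outside it. Orthogonality of the columns of $\mathcal S$ then gives $R(e,e')=O(\ell\epsilon)$, and $\operatorname{tr}(\Pi-\Pi^2)=o(1)$. Since $0\le\Pi\le1$, its trace is within $o(1)$ of an integer.

(c) *It is local.* For $a,b$ near the middle of the bottom side of $Q_1$,
$$G^1_{Q_3}(b,a)-G^1_{Q_1}(b,a)=\sum_{u\in Q_3\setminus Q_1,\ v\in Q_1}G^1_{Q_3}(b,u)\,z_uS(u,v)\,G^1_{Q_1}(v,a).$$
Only $u$ in column $\ell$ contribute, so the difference is $O(\ell\epsilon^2)$. Thus $Q_1$ and $Q_3$ give the same $J$ there, up to $o(1)$. The same holds for $Q_2$ and $Q_3$.

Let $\chi$ be the mean of $J$ over the two gaps next to a lead. By (a) and (b), $\chi$ is within $o(1)$ of one half-integer all around the ring. So it has a definite sign. By (c), the signs agree if all three rectangles are short-ranged.

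The diagonal reflection of a square fixes its lower left lead and reverses the ring. The two signs are therefore equally likely. Since $Q_1$ and $Q_2$ are independent, all three rectangles are short-ranged with probability at most $\frac12$. So one of them, $Q$, fails to be short-ranged with probability at least $\frac16$.

It remains to restore $\zeta$. For a unit vector $v$, the number $v^\dagger G_Q^1v$ has positive real part. It is analytic in a common factor of all phases and equals $1$ when that factor vanishes. The mean value property of its square root gives $\langle|v^\dagger G^1_Qv|^{1/2}\rangle\le\sqrt2$.

By polarization, $\langle|G^1_Q(b,a)|^{1/2}\rangle\le4$. Hence $\|G_Q^1\|\le\ell^9$ with probability $1-O(\ell^{-1/2})$. On that event $\|G_Q-G_Q^1\|\le2\ell^{18}/N\le\epsilon/2$, which proves the lemma. ∎

The next lemma makes such a connection start on a prescribed curve.

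**Lemma 5.** *Let $\ell$ be as above and let $\mathbf n$ be a unit vector along an axis. Let $\gamma$ be a fixed path of diameter at most $\ell$, whose endpoints differ by at least $d\ge6$ perpendicular to $\mathbf n$. There is a rectangle $Q$ of diameter at most $2\ell$, meeting $\gamma$, with the following property. With probability at least $cd/\ell$, there are $e\in\gamma\cap Q$ and $b\in Q$ with*
$$(b-e)\cdot\mathbf n\ge\ell/20,\qquad|G_Q(b,e)|\ge N^{-3}.$$

*Proof.* After rotating the rectangle $Q_0$ of Lemma 4, we have $(b-a)\cdot\mathbf n\ge\ell/10$ with probability at least $\frac1{28}$. On this event, (E1) gives a path from $a$ to $b$ along which $|G_{Q_0}(b,\cdot)|>N^{-3}$. Let $\pi$ be its initial part, stopped when it has advanced $\lfloor\ell/20\rfloor$ along $\mathbf n$. Every $e\in\pi$ satisfies both required inequalities.

Consider the group generated by the even translations and the glide along $\mathbf n$. We claim that at least $cd\ell$ of its elements $\sigma$ make $\sigma\pi$ meet $\gamma$.

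Cut a path at its last visits to the classes of $\mathbb Z^2/2\mathbb Z^2$. This leaves at most four pieces with displacements in $2\mathbb Z^2$, joined by single steps. So $\pi$ and $\gamma$ have pieces with displacements $u,v\in2\mathbb Z^2$ such that $|u_\parallel|\ge c\ell$ and $|v_\perp|\ge cd$. After applying the glide to $\pi$ if necessary, $|u\times v|\ge|u_\parallel v_\perp|$.

Extend the two pieces periodically, with periods $u$ and $v$. Any translate of one infinite path crosses the other at a site. Thus each coset of $\mathbb Zu+\mathbb Zv$ in $2\mathbb Z^2$ contains a translation making the two pieces meet. There are $|u\times v|/4$ cosets, which proves the claim.

At most $C\ell^2$ elements $\sigma$ make $\sigma Q_0$ meet $\gamma$. Averaging over the disorder, one of them has $\mathbb P[\sigma\pi\text{ meets }\gamma]\ge cd/\ell$. By symmetry, $Q=\sigma Q_0$ has the required property. ∎

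### D. Proof of Lemma 2

Let $o$ be a rightmost link of $K$. Since $K$ is connected and contains $\Sigma$, it contains a path $\gamma_0$ from $o$, stopped on first reaching distance $\ell_0$. The whole construction will stay within $245\ell_0\le M/4$ of $o$. There $\Omega$ coincides with the planar network.

We first obtain a path $\gamma_1$ with vertical extent. If the endpoints of $\gamma_0$ differ vertically by $\ell_0$, take $\gamma_1=\gamma_0$.

Otherwise they differ horizontally by $\ell_0$. Apply Lemma 5 to $\gamma_0$ and $\omega_1$, with $\mathbf n$ vertical and $\ell=2\ell_0$. With probability at least $c$, it gives $e\in\gamma_0$ and a link $b$ at least $\ell_0/10$ higher, in a rectangle $Q'$. By (E1), $Q'$ contains a path $\gamma_1$ from $e$ to $b$ along which $|G_{Q'}(\cdot,e)|>N^{-5}$. We choose it using only the phases of $\omega_1$ in $Q'$.

In both cases $\gamma_1$ lies within $5\ell_0$ of $o$. Given $\gamma_1$, apply Lemma 5 to it and $\omega_2$, with $\mathbf n$ pointing right and $\ell=120\ell_0$. With probability at least $c$, it gives $f\in\gamma_1$ and $b'$ in a rectangle $Q''$, with $|G_{Q''}(b',f)|\ge N^{-3}$. The link $b'$ lies at least $6\ell_0$ to the right of $f$, hence at least $\ell_0$ to the right of $o$.

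So far only the phases of $\omega_1$ in $Q'$ and of $\omega_2$ in $Q''$ have been used. Apply (E3) to each configuration. With conditional probability at least $\frac14$, we have $f\in\mathcal C_{\omega_1}K$ and $b'\in\mathcal C_{\omega_2}(\{f\})$. ∎

### E. Proof of Lemma 3

Attach leads at columns $-1$ and $L+1$. Up to phases and a factor $\zeta/2$, the entries defining $\tau_L$ are those of the transmission matrix $t$. The inverse of $t$ is a block of the inverse transfer matrix across $L+2$ layers, each of bounded norm. This gives $\tau_L\ge e^{-CL}$. Since $\|t\|=1/\cosh\kappa_1$ at $\zeta=1$, we also have
$$\lambda_1=-\lim_{L'\to\infty}\langle\ln\tau_{L'}\rangle_{\zeta=1}/L' .$$

Place $m$ copies of $H$ in a row, separated by gaps of three columns. The last column is then $L'=m(L+4)-4$. Fix the phases in the blocks, and let $(e_n,f_n)$ attain $\tau_L$ in block $n$.

In the gap after block $n$, keep a single directed path. It enters in the row of $f_n$, follows the middle column to the row of $e_{n+1}$, and leaves along that row. Getting from $f_n$ to $e_{n+1}$ takes at most $M+2$ steps, each of amplitude at least $\frac12$. Set all other phases in the gaps to zero.

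Both rows are even, so no wave can return to an earlier block. Hence the Green function from $e_1$ to $f_m$ is the product of the block entries and the step amplitudes. By (J1),
$$\langle\ln\tau_{L'}\rangle\ge m\big[\langle\ln\tau_L\rangle-(M+2)\ln2\big].$$

Finally, regard $\zeta$ as a complex variable. The Green function is analytic for $|\zeta|\le1$. Indeed, a bound state with $|\zeta|=1$ would vanish on the first column, and then everywhere by the transfer matrix. So $\ln\tau_{L'}$ is subharmonic in $\zeta$. Its disorder average depends only on $|\zeta|$ and therefore increases with $|\zeta|$. Letting $m\to\infty$ proves the lemma. ∎

## II. Comparison with previous works

| Work | Statement at criticality | Basis |
|---|---|---|
| Slevin and Ohtsuki [3] | $\Gamma_c/\pi\approx0.248$ | fit, one power correction |
| Amado *et al.* [4] | $\Gamma_c/\pi\approx0.223$ | fit, logarithmic corrections |
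| Obuse *et al.* [2] | $\Gamma_c/\pi=0.257\pm0.002$ | fit to Eq. (1) |
| Zirnbauer [6]; Mu *et al.* [8] | $\Delta_q=q(1-q)/4$, implying $\Gamma_c/\pi=1/4$ | proposed field theory, numerics |
| Marston and Tsai [11] | criticality of the spin chain | numerics, twist argument |
| Asch *et al.* [9] | $\xi_M<\infty$ for each $M$ | proof |
| Present work | $\Gamma_M\le2\mathfrak g(M/2)$ for $M\in4\mathbb N$; $\Gamma_M\le C\ln M$ | proof |

## References

[1] J. T. Chalker and P. D. Coddington, J. Phys. C **21**, 2665 (1988).

[2] H. Obuse, I. A. Gruzberg, and F. Evers, Phys. Rev. Lett. **109**, 206804 (2012); arXiv:1205.2763.

[3] K. Slevin and T. Ohtsuki, Phys. Rev. B **80**, 041304 (2009). See also arXiv:2304.06223.

[4] M. Amado, A. V. Malyshev, A. Sedrakyan, and F. Domínguez-Adame, Phys. Rev. Lett. **107**, 066402 (2011).

[5] M. Puschmann, P. Cain, M. Schreiber, and T. Vojta, Phys. Rev. B **99**, 121301 (2019).

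[6] M. R. Zirnbauer, Nucl. Phys. B **941**, 458 (2019).

[7] E. J. Dresselhaus, B. Sbierski, and I. A. Gruzberg, arXiv:2101.01716.

[8] S. Mu, A. A. Saberi, and M. R. Zirnbauer, arXiv:2606.21679.

[9] J. Asch, O. Bourget, and A. Joye, Ann. Henri Poincaré **11**, 1341 (2010); arXiv:1001.3625.

[10] F. Germinet, A. Klein, and J. H. Schenker, Ann. Math. **166**, 215 (2007).

[11] J. B. Marston and S.-W. Tsai, Phys. Rev. Lett. **82**, 4906 (1999).

[12] E. Lieb, T. Schultz, and D. Mattis, Ann. Phys. **16**, 407 (1961).

[13] L. S. Levitov and G. B. Lesovik, JETP Lett. **58**, 230 (1993).

[14] L. Molinari, J. Phys. A **30**, 983 (1997).

[15] R. Kenyon, A. Okounkov, and S. Sheffield, Ann. Math. **163**, 1019 (2006).

[16] B. Efron and C. Stein, Ann. Statist. **9**, 586 (1981).

[17] K. Mahler, Mathematika **7**, 98 (1960).

[18] O. N. Dorokhov, Solid State Commun. **51**, 381 (1984).

[19] M. Aizenman and S. Molchanov, Commun. Math. Phys. **157**, 245 (1993).

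[20] D. Reimer, Combin. Probab. Comput. **9**, 27 (2000). The continuous version is in R. Arratia, S. Garibaldi, and A. W. Hales, arXiv:1508.05337.

[21] A. Kitaev, Ann. Phys. **321**, 2 (2006), Appendix C.
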